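# Counting models faster than 2^m: from savings 1/k to 1/polylog k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the satisfying assignments of a $k$-CNF with $m$ clauses deterministically in time $O^*(2^{m-m/(\log k)^{7+o(1)}})$, uniformly for $k\le 2^{m^{1/14}}$. Jain, Peng, Stephan and Xiao obtained $O^*(2^{m-m/(5k)})$. The recent subexponential bounds give no gain once $k\gg\sqrt{\log m}$. Our algorithm also handles formulas of unbounded width and polynomial size, in time $2^{m-m/\mathrm{polylog}\,m}$. If every variable occurs at most $d$ times, it saves a fraction $d^{-7-o(1)}$ of the exponent, compared with $2^{-\Theta(2^d)}$ from the hyperclique algorithm of Alman, Li, Pant, Pratt and Williams. The same savings hold for Max-$d$-SAT.

## 1. Introduction

Logarithms are to base 2, except for $\ln$. The notation $O^*$ hides a fixed polynomial in the input length, independent of all other parameters. An algorithm running in time $O^*(2^{(1-\gamma)m})$ has *savings* $\gamma$.

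### Previous results

Inclusion–exclusion solves #SAT with $m$ clauses in time $O^*(2^m)$ [Iwa]. Jain, Peng, Stephan and Xiao [JPSX] obtained savings $1/(5k)$ for #$k$-SAT. They also studied #$d$-occ-SAT, in which each variable occurs in at most $d$ clauses. They obtained time $O^*(2^{\omega m/3})$ for $d=2$, and showed that the general case is at least as hard as #Max-$d$-SAT on $m$ variables.

Two later developments improve on parts of this picture.

* **Small clause width.** OpenAI [OAI1] and Anthropic [Ant] announced refutations of the Exponential Time Hypothesis. The bound of [Ant] in terms of clauses, as quoted in [Maj], is $2^{O(km/\sqrt{\log m})}$. This is subexponential for fixed $k$, but trivial for $k\gg\sqrt{\log m}$.
* **Bounded occurrence.** Alman, Li, Pant, Pratt and Williams [ALPPW] evaluate the $K$-hyperclique polynomial on $N$ vertices in $O(N^{K-\varepsilon_K})$ operations, with $\varepsilon_K=2^{-\Theta(2^K)}$. Through inclusion–exclusion, this gives savings $2^{-\Theta(2^d)}$ for #$d$-occ-SAT. Fischer [Fis] also refuted the hyperclique hypothesis, as did Chan, Itakura, Ma and Yu [CIMY] in the 3-uniform case. We compare with the explicit constant of [ALPPW], and have not checked the dependence on $K$ in [Fis].

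For Max-SAT with $n$ variables and $\Delta n$ clauses, Alman, Chan and Williams [ACW] obtained randomized savings $\Omega(1/(\Delta^{1/3}\log^{7/3}\Delta))$, provided $\Delta n\ll n^4/\log^{10}n$.

### New results

For $x\ge2$ put
$$\delta(x)=\frac1{x^7\log^3x}.$$
In the statements below, $c>0$ is an absolute constant, and all algorithms are deterministic.

**Theorem 1.** Let $\varphi$ be a CNF formula with $m$ clauses, $n$ variables and integer literal weights.

1. If $n\le 2^\ell m$ and $2\le\ell\le m^{1/14}$, the weighted model count of $\varphi$ can be computed in time $O^*(2^{(1-c\delta(\ell))m})$. In particular, for $4\le k\le 2^{m^{1/14}}$, weighted #$k$-SAT can be solved in time
$$O^*\Big(2^{\,m-\frac{cm}{(\log k)^7(\log\log k)^3}}\Big).$$
2. If every variable occurs in at most $d$ clauses and $2\le d\le m^{1/14}$, the weighted model count can be computed in time $O^*(2^{(1-c\delta(d))m})$.

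| Problem | Previous savings | New savings |
|---|---|---|
| #$k$-SAT, $k\gg\sqrt{\log m}$ | $1/(5k)$ [JPSX] | $(\log k)^{-7-o(1)}$ |
| #SAT, any width, $n=\mathrm{poly}(m)$ | none from the bounds above | $(\log m)^{-7-o(1)}$ |
| #$d$-occ-SAT | $2^{-\Theta(2^d)}$, via [ALPPW] | $d^{-7-o(1)}$ |

**Theorem 2.**

1. For a CNF on $n$ variables, we can count, for every $j$, the assignments that satisfy exactly $j$ clauses:
   * in time $O^*(2^{(1-c\delta(d))n})$, if all clauses have width at most $d$ and $2\le d\le n^{1/14}$;
   * in time $O^*(2^{(1-c\delta(\ell))n})$, if there are at most $2^\ell n$ clauses of any width and $2\le\ell\le n^{1/14}$.
2. For fixed $K\ge3$, the $K$-hypercliques of a $(K-1)$-uniform hypergraph on $N$ vertices can be counted in time $O(N^{K-c/(K^6\log^3K)})$.

**What is not improved.** For fixed $k$, the algorithms of [Ant, OAI1] remain faster. For $d=2$, so does the algorithm of [JPSX]. Our constant $c$ is tiny, so we claim an improvement over [ALPPW] only for sufficiently large $d$. Our algorithms use exponential space.

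### Method and credit

We write the count as a product of diagonal matrices applied to a vector, where each matrix ignores one block of variables. Between consecutive matrices we split the identity into a low-rank matrix plus a combination of permutations. These permutations carry most of one ignored block to the next. Only the short vectors at the low-rank places are stored.

Between two low-rank places, some variables are never read. The map between the two short vectors therefore applies the same small matrices to very many vectors, and this can be done in nearly linear time. There is no recursion on the number of matrices, so the losses do not compound.

Several ingredients come from earlier work.

* Splitting the identity by variable swaps comes from [ALPPW], who note a related decomposition in [OAI1].
* Interpolating parity on the middle weights is as in Alman and Williams [AW].
* Section 2 uses the tools of Bini [Bin] and Schönhage [Sch]. Its use of polynomial multiplication, and its separation of products that share a factor, adapt ideas I recall from OpenAI's proof that $\omega\le9/4$ [OAI2]. I claim no new matrix multiplication exponent. The proof is included because we need an explicit algorithm that is uniform in its parameter.
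* The width reduction in Section 4 is Schuler's [Schu].

The proofs do not assume any result of the 2026 preprints.

## 2. One matrix times many vectors

**Lemma 3.** Let $h\ge25$ be an integer and let $p>5h^5$ be prime. Over $\mathbb F=\mathbb F_p$, a $b\times b$ matrix can be multiplied by $M$ vectors in
$$2^{O(h^3\log h)}\,(1+\log b)\;b^{1+7/h}\,\big(M+b^{13h\ln h}\big)$$
operations. This includes the cost of constructing the algorithm.

*Proof.* Write $\langle a,a',M\rangle$ for the bilinear map that multiplies an $a\times a'$ matrix by $M$ vectors. A *scheme* for a bilinear map $\Phi$ with $r$ *calls of size $a$* is an identity
$$\Phi(X,Y)=\sum_{i=1}^r\gamma_i\big(\alpha_i(X)\,\beta_i(Y)\big).$$
Here $\alpha_i,\beta_i,\gamma_i$ are linear maps, $\alpha_i(X)$ is an $a\times a$ matrix, and $\beta_i(Y)\in\mathbb F^a$.

In an *approximate scheme of degree $e$*, the coefficients are Laurent polynomials in $\eta$, and the right side equals $\Phi+\eta\Phi_1+\dots+\eta^e\Phi_e$. Under tensor products, the numbers and sizes of calls multiply and the degrees add. Evaluating at $\eta=1,\dots,e+1$ and interpolating gives an exact scheme with $(e+1)r$ calls, provided $p>e+1$.

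**Step 1: a bidiagonal matrix.** For $h\times h$ matrices $S,S'$, let $E(S,S')$ be the block matrix of the map
$$(y_0,\dots,y_{h-1})\mapsto(Sy_i+S'y_{i-1})_{0\le i\le h},\qquad y_i\in\mathbb F^h,\quad y_{-1}=y_h=0.$$

Let $X$ be an $(h+1)\times h$ matrix with rows $X_0,\dots,X_h$. Let $S$ have rows $X_0,\dots,X_{h-1}$, and let $S'$ have rows $-X_1,\dots,-X_h$. Then entry $a$ of output block $i$ is $z_{a,i}=X_ay_i-X_{a+1}y_{i-1}$. For $0\le a\le h$ and $0\le i<h$, telescoping gives
$$X_ay_i=\begin{cases}\ \ \sum_{j=0}^{i}z_{a+i-j,\,j}&\text{if }a+i<h,\\[2pt] -\sum_{j=i+1}^{h}z_{a+i-j,\,j}&\text{if }a+i\ge h.\end{cases}$$
Thus $I_h\otimes X=J\,E(S,S')$ for a fixed integer matrix $J$. Transposing gives $I_h\otimes X^{\mathsf T}=E(S,S')^{\mathsf T}J^{\mathsf T}$.

So, up to fixed linear maps, one application of a matrix $E(\cdot,\cdot)$ computes $\langle h+1,h,h\rangle$. One application of a matrix $E(\cdot,\cdot)^{\mathsf T}$ computes $\langle h,h+1,h\rangle$.

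**Step 2: both kinds at once.** Put $B=h^2$. Take four $h\times h$ matrices $S_{\alpha\beta}$, for $\alpha,\beta\in\{0,1\}$. Take vectors $y_{i,j}\in\mathbb F^h$ for $0\le i<(2h+1)B$ and $0\le j<B$, and set $y_{i,j}=0$ outside this range. The vectors
$$z_{i,j}=\sum_{\alpha,\beta}S_{\alpha\beta}\,y_{i-\alpha,\,j-\beta}$$
are the coefficients of a product of two bivariate polynomials. Evaluation and interpolation on a grid compute all of them with
$$r=((2h+1)B+1)(B+1)\le(2h+1)(B+1)^2$$
calls of size $h$.

Let $\bar i=i\bmod(2h+1)$. Call the input $y_{i,j}$ *low* if $\bar i<h$, and *high* otherwise. Before computing the $z_{i,j}$, multiply each low input by $\eta^{-j}$ and each high input by $\eta^{j+1}$. For each $(i,j)$ in the input range, produce the following output.

* **If $\bar i\le h$, output $\eta^jz_{i,j}$.** A low input $y_{i-\alpha,j-\beta}$ occurs with the power $\eta^\beta$. A high input occurs with the power $\eta^{2j-\beta+1}$, whose exponent lies in $[1,2B]$. So the constant term is $S_{00}y_{i,j}+S_{10}y_{i-1,j}$ with high inputs omitted.
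* **If $\bar i>h$, output $\eta^{-j-1}z_{i,j+1}$.** Only high inputs occur, with the power $\eta^{1-\beta}$. The constant term is $S_{01}y_{i,j}+S_{11}y_{i-1,j}$.

Fix $j$ and one of the $B$ periods of $i$. The constant terms apply $E(S_{00},S_{10})$ to the $h$ low inputs of that period, and $E(S_{11}^{\mathsf T},S_{01}^{\mathsf T})^{\mathsf T}$ to its $h+1$ high inputs. These two matrices can be chosen independently. By Step 1, we have an approximate scheme of degree $2B$, with $r$ calls of size $h$, for the direct sum
$$\langle h+1,h,hB^2\rangle\oplus\langle h,h+1,hB^2\rangle .$$

**Step 3: a tensor power.** Put $t=h^3$ and take the $2t$-th tensor power. Among its direct summands are $\binom{2t}t$ copies of
$$\langle h^t(h+1)^t,\;h^t(h+1)^t,\;(hB^2)^{2t}\rangle.$$
Keep these, and give the same matrix to all of them. Define
$$a=h^{2t},\qquad N=\lfloor(1+1/h)^t\rfloor,\qquad M_0=\tbinom{2t}{t}(hB^2)^{2t},\qquad r_0=(4Bt+1)r^{2t}.$$
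Since $aN\le h^t(h+1)^t$, interpolation in $\eta$ gives an exact scheme for $\langle aN,aN,M_0\rangle$ with $r_0$ calls of size $a$. Its coefficients can be computed in $2^{O(h^3\log h)}$ operations.

We have $h^2-h\le\ln N\le h^2$. Using $\binom{2t}t\ge4^t/(2t+1)$ and $h\ge25$,
$$\frac{r_0}{M_0}\le(4Bt+1)(2t+1)\Big(1+\frac1{2h}\Big)^{2t}\Big(1+\frac1B\Big)^{4t}\le15h^8e^{h^2+4h}\le N^{1+7/h}.$$
Also $N\le M_0$, and $\ln M_0\le2h^3\ln(2h^5)\le13h\ln h\cdot\ln N$.

**Step 4: recursion.** The scheme stays valid when the entries of its inputs are matrix blocks. It therefore reduces $\langle aN^u,aN^u,M_0^u\rangle$ to $r_0$ instances with parameter $u-1$. The linear maps cost $2^{O(h^3\log h)}(NM_0)^u$ operations. Solving the recurrence gives total cost
$$2^{O(h^3\log h)}(u+1)\big(M_0N^{1+7/h}\big)^u.$$
Take $u=\lceil\log_Nb\rceil$, so that $N^u\le Nb$ and $M_0^u\le M_0\,b^{13h\ln h}$. Pad the matrix with zeros, and process the vectors in at most $M/M_0^u+1$ batches. This gives the stated bound. ∎

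## 3. Products of functions that each ignore one row

Fix integers $K\ge3$ and $s\ge1$, and set
$$\Lambda=128K^2s,\qquad R=64Ks,\qquad h=896K^2\lceil\log 2K\rceil,$$
$$\kappa=\lceil2h^2\ln h\rceil,\qquad q=2^\kappa,\qquad b=(2K)^\Lambda.$$
Since $\log b\le hs/7$, these parameters satisfy
$$b^{7/h}\le2^s,\qquad b^{13h\ln h}\le q^s,\qquad 2^{5s}b^K\le q^s,\qquad q\ge8K.\tag{1}$$

Let $Q=\{0,1\}^\kappa$ and $\Omega=Q^{\mathbb Z_K}$. We view an element of $\Omega^\Lambda$ as an array over $Q$ with $K$ rows and $\Lambda$ columns. The number of arrays is $V=q^{K\Lambda}$.

In this section, $\tilde O$ hides a factor $2^{O(K^6\log^4K)}\cdot\mathrm{poly}(s,\log p)$. This covers the factor $2^{O(h^3\log h)}(1+\log b)$ in Lemma 3. It also covers the cost of indexing vectors, whose indices have $O(\log V)$ bits.

**Proposition 4.** Let $p>\max(5h^5,\Lambda)$ be prime and let $\mathbb F=\mathbb F_p$. Let $F_1,\dots,F_K:\Omega^\Lambda\to\mathbb F$, where $F_j$ does not depend on row $j$. Then
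$$Z=\sum_{x\in\Omega^\Lambda}F_1(x)\cdots F_K(x)$$
can be computed with $\tilde O(2^{-2s}V)$ steps and evaluations of the $F_j$.

We work in the space $\mathbb F^{\Omega^\Lambda}=(\mathbb F^\Omega)^{\otimes\Lambda}$, with standard basis $(e_x)$. Let $D_j$ be the diagonal matrix with entries $F_j(x)$, and let $\mathbf 1$ be the all-ones vector. Then
$$Z=\mathbf 1^{\mathsf T}D_K\cdots D_1\mathbf 1.$$

### 3.1 Splitting the identity

For $0\le j\le K$, let $\sigma_j$ be the reflection $r\mapsto2j+1-r$ of $\mathbb Z_K$. It exchanges $j$ and $j+1$. These reflections generate a group $G$ of order at most $2K$, which acts on $\Omega$ by permuting the entries of a column. For $A\subseteq[\Lambda]$, let $\sigma_j^A$ apply $\sigma_j$ to every column in $A$. We use the same symbol for the corresponding permutation matrix.

Define a basis $\mathcal B_j$ of $\mathbb F^\Omega$ as follows.

* For each fixed point $\xi$ of $\sigma_j$, take $e_\xi$.
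* For each 2-cycle $\{\xi,\xi'\}$, take $e_\xi+e_{\xi'}$ and $e_\xi-e_{\xi'}$. Call the latter vector *odd*.

A fixed point has equal entries in rows $j$ and $j+1$, so at most a $1/q$ fraction of $\Omega$ is fixed. The fraction of odd vectors in $\mathcal B_j$ therefore lies in $[\frac12-\frac1{2q},\frac12]$.

The *weight* of a vector in the product basis $\mathcal B_j^{\Lambda}$ is its number of odd factors. Call the vector *exceptional* if its weight $w$ satisfies $|w-\Lambda/2|>R/2$. Let $U_j$ be the span of the exceptional vectors, and let $\Pi_j$ be the coordinate projection onto $U_j$ in this basis. We always store an element of $U_j$ by its exceptional coordinates.

Let $P\in\mathbb F[T]$ have degree at most $R$, with $P(w)=(-1)^w$ at the $R+1$ integers $w$ satisfying $|w-\Lambda/2|\le R/2$. It exists because $p>\Lambda$. Put
$$W_j=\sum_{\lambda=1}^\Lambda\frac{\mathrm{Id}-\sigma_j^{\{\lambda\}}}2,\qquad H_j=\sigma_j^{[\Lambda]}P(W_j),\qquad L_j=\mathrm{Id}-H_j .$$
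On a basis vector of weight $w$, the matrix $W_j$ has eigenvalue $w$, and $H_j$ has eigenvalue $(-1)^wP(w)$. Hence $L_j$ is diagonal in $\mathcal B_j^\Lambda$, and $L_j=L_j\Pi_j$.

On the other hand, $P(W_j)$ is a polynomial of degree at most $R$ in the commuting involutions $\sigma_j^{\{\lambda\}}$. Therefore
$$H_j=\sum_{|A|\le R}c_A\,\sigma_j^{[\Lambda]\setminus A},\tag{2}$$
with coefficients $c_A$ computable in time $\tilde O(2^{\Lambda})$.

We need the exceptional vectors to be rare even after $s$ columns are deleted. Let $\mathcal C_j\subseteq\mathcal B_j^{\Lambda-s}$ consist of the vectors whose weight $w'$ satisfies
$$|w'-(\Lambda-s)/2|>(R-s)/2.$$

**Lemma 5.** For every set $I$ of $s$ columns, $U_j\subseteq\mathbb F^{\Omega^I}\otimes\operatorname{span}\mathcal C_j$. The latter space has dimension $q^{Ks}|\mathcal C_j|\le2\cdot2^{-5s}V$.

*Proof.* The weight on $I$ differs from $s/2$ by at most $s/2$. This gives the inclusion.

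The weight of a uniformly random element of $\mathcal B_j^{\Lambda-s}$ is binomial, with mean within $\Lambda/(2q)\le8Ks$ of $(\Lambda-s)/2$. For an element of $\mathcal C_j$, the weight deviates from this mean by more than $32Ks-s/2-8Ks\ge16Ks$. By Hoeffding's inequality, this has probability at most
$$2\exp\big(-2(16Ks)^2/\Lambda\big)=2e^{-4s}\le2\cdot2^{-5s}.\qquad∎$$

### 3.2 Moving between the small subspaces

For $0\le i<j\le K$ define
$$T_{ij}=D_jH_{j-1}D_{j-1}\cdots H_{i+1}D_{i+1}.$$
In particular, $T_{i,i+1}=D_{i+1}$.

**Lemma 6.** Given $v\in U_i$, the vector $\Pi_jT_{ij}v$ can be computed at cost $\tilde O(2^{-2s}V)$.

*Proof.* **Grouping the terms.** Expand $T_{ij}$ by (2). The terms are indexed by tuples $(A_{i+1},\dots,A_{j-1})$, of which there are at most $2^{K\Lambda}\le b^K$. Up to its scalar coefficient, such a term acts by
$$e_x\mapsto\prod_{r=i+1}^jF_r(x^{(r)})\;e_{x^{(j)}},\qquad\text{where }x^{(i+1)}=x,\quad x^{(r+1)}=\sigma_r^{[\Lambda]\setminus A_r}x^{(r)}.\tag{3}$$

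The union of the sets $A_r$ has size at most $KR=\Lambda/2$. Fix a partition of the columns into $64K^2$ groups of size $2s$. Some group contains a set $I$ of $s$ columns that is disjoint from every $A_r$. Assign the term to the first such $I$.

This gives $T_{ij}=\sum_IT_I$, with at most $64K^24^s$ summands. It suffices to compute each $\Pi_jT_Iv$ at cost $\tilde O(2^{-4s}V)$.

**Entries that are never read.** Fix $I$. Write an array as $x=(y,z,x')$, where

* $y\in Q^I$ consists of the entries in row $i+1$ of the columns $I$;
* $z$ consists of the other entries of those columns;
* $x'\in\Omega^{\Lambda-s}$ consists of the remaining columns.

Every term assigned to $I$ applies the same permutation $\tau=\sigma_{j-1}\cdots\sigma_{i+1}$ to the columns in $I$. Since $\sigma_r$ sends row $r$ to row $r+1$, the entries $y$ lie in row $r$ of $x^{(r)}$, for every $r$. This is the row that $F_r$ ignores. So the product in (3) does not depend on $y$, and
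$$T_I\big(e_{(y,z)}\otimes e_{x'}\big)=e_{\tau(y,z)}\otimes S_z\,e_{x'}\tag{4}$$
for a matrix $S_z$ that is **independent of $y$**.

**Small blocks.** By (3), $S_z$ preserves the subspace $\mathbb F^{\mathcal O}$ for every orbit $\mathcal O$ of $G^{\Lambda-s}$ on $\Omega^{\Lambda-s}$. Each orbit has at most $b$ elements. Every vector of $\mathcal B_i^{\Lambda-s}$ or $\mathcal B_j^{\Lambda-s}$ is supported on a single orbit. Hence $S_z$, written with input basis $\mathcal B_i^{\Lambda-s}$ and output basis $\mathcal B_j^{\Lambda-s}$, is block diagonal with one block per orbit.

We compute all these blocks directly. There are $V/q^s$ pairs $(z,x')$. For each pair, evaluate the at most $b^K$ terms (3) with an arbitrary fixed $y$. Then change bases, using $O(|\mathcal O|^3)\le O(b^2|\mathcal O|)$ operations per block. By (1), the total cost is
$$\tilde O(b^KV/q^s)\le\tilde O(2^{-5s}V).$$

In each block, keep only the columns indexed by $\mathcal C_i$ and the rows indexed by $\mathcal C_j$. Let $b_{\mathcal O}$ be the larger dimension of what remains. Then
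$$b_{\mathcal O}\le b,\qquad\sum_{\mathcal O}b_{\mathcal O}\le|\mathcal C_i|+|\mathcal C_j|.$$

**Applying the blocks.** By Lemma 5, we can write
$$v=\sum_{y,z}e_{(y,z)}\otimes v_{y,z},\qquad v_{y,z}\in\operatorname{span}\mathcal C_i.$$
To obtain this form, change from $\mathcal B_i$ to the standard basis in each column of $I$. This takes $s$ rounds of $2\times2$ transformations on $O(2^{-5s}V)$ coordinates.

By (4) and Lemma 5, the vector $\Pi_jT_Iv$ is determined by the $\mathcal C_j$-coordinates of the vectors $S_zv_{y,z}$. For fixed $z$ and $\mathcal O$, computing these coordinates means multiplying one retained block by $q^s$ vectors, one for each $y$. By Lemma 3 and (1), this costs
$$\tilde O\big(b_{\mathcal O}\,b^{7/h}(q^s+b^{13h\ln h})\big)\le\tilde O(b_{\mathcal O}\,2^sq^s).$$
Sum over all orbits and the $q^{(K-1)s}$ values of $z$. By Lemma 5, the total is
$$\tilde O\big(2^sq^{Ks}(|\mathcal C_i|+|\mathcal C_j|)\big)\le\tilde O(2^{-4s}V).$$

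Finally, apply $\tau$, change to the basis $\mathcal B_j$ in the columns of $I$, and discard the coordinates that are not exceptional. This costs $\tilde O(2^{-5s}V)$ and yields $\Pi_jT_Iv$. ∎

### 3.3 Proof of Proposition 4

For $j\ge1$ put $u_j=D_j\cdots D_1\mathbf 1$ and $v_j=L_ju_j\in U_j$. Put $v_0=\mathbf 1$. Vectors of weight zero are exceptional, and $\mathbf 1$ is the sum of the weight-zero vectors of $\mathcal B_0^\Lambda$. Hence $v_0\in U_0$.

We have $u_1=D_1v_0$ and $u_{j+1}=D_{j+1}(v_j+H_ju_j)$. By induction, $u_j=\sum_{i<j}T_{ij}v_i$. Therefore
$$\Pi_ju_j=\sum_{i<j}\Pi_jT_{ij}v_i,\qquad v_j=L_j(\Pi_ju_j).$$
We use these formulas for $j=1,\dots,K$ in turn. This takes $O(K^2)$ applications of Lemma 6, together with the diagonal maps $L_j$. The full vectors $u_j$ are never formed.

Every basis vector of positive weight has coordinate sum zero. Hence $Z=\mathbf 1^{\mathsf T}u_K=\mathbf 1^{\mathsf T}\Pi_Ku_K$, which we compute from the stored coordinates. ∎

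## 4. Sums of products over the Boolean cube

Consider a sum
$$Z=\sum_{y\in\{0,1\}^\nu}\prod_{e=1}^gf_e(y),\tag{5}$$
where the $f_e$ are integer-valued functions that can be evaluated in polynomial time.

**Proposition 7.** There is an absolute constant $c_0\in(0,1)$ with the following property. If each $f_e$ depends on a given set of at most $d$ variables, where $d\ge2$, then $Z$ can be computed in time
$$O^*\big(2^{(1-c_0\delta(d))\nu+O(d^6\log^4d)}\big).$$
If $d\le\nu^{1/14}$, this is $O^*(2^{(1-c_0\delta(d)/2)\nu})$.

*Proof.* Take $K=d+1$, and $\kappa$ as in Section 3. Put
$$\rho=128K^2\kappa=O(K^6\log^3K),\qquad s=\lfloor\nu/(K\rho)\rfloor.$$
If $s=0$, use exhaustive search.

Otherwise choose $K$ disjoint sets of $\rho s=\Lambda\kappa$ variables, and regard them as the rows of an array. Each factor misses at least one row. Assign it to such a row, and let $F_j$ be the product of the factors assigned to row $j$. Apply Proposition 4 for every assignment to the variables outside the array. This computes $Z\bmod p$ for any prime $p>5\nu^5$, because $h,\Lambda\le\nu$.

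The integer $Z$ has polynomially many bits. So polynomially many primes of polynomial magnitude determine it by Chinese remaindering.

In both cases the time is $O^*(2^{\nu-2s+O(d^6\log^4d)})$, and $2s\ge2\nu/(K\rho)-2$. This proves the first bound. If $\nu\ge d^{14}$, then $\delta(d)\nu\ge d^7/\log^3d$. The term $O(d^6\log^4d)$ is then at most $c_0\delta(d)\nu/2+O(1)$. ∎

**Proposition 8.** Suppose that each $f_e$ in (5) is given as a function of at most two conjunctions of literals, of any width. If $g\le2^{\ell+1}\nu$ and $2\le\ell\le\nu^{1/14}$, then $Z$ can be computed in time $O^*(2^{(1-\Omega(\delta(\ell)))\nu})$.

*Proof.* Let $w=\lceil C\ell\rceil$ for a sufficiently large absolute constant $C\ge4$. We keep all conjunctions simplified, so each is either constant or has its literals on distinct unassigned variables.

While some conjunction $\chi$ has more than $w$ literals, let $\chi_0$ be the conjunction of its first $w$ literals. Split the sum into two parts.

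* **$\chi_0=1$.** Substitute the forced values of these $w$ variables.
* **$\chi_0=0$.** Replace $\chi$ by $0$, and add the factor $1-\chi_0$.

Neither branch creates a long conjunction, and the second removes one. So every path has at most $2g$ steps of the second kind.

Consider the paths to leaves that have exactly $r$ steps of the first kind. Pad each at the end with steps of the second kind, to length $2g+r$. No path to a leaf is a prefix of another, so padding is injective. Hence there are at most $\binom{2g+r}r$ such leaves. Each has $\nu-wr$ variables, and each of its factors depends on at most $2w$ of them.

Apply Proposition 7 at the leaves, and put $\gamma=c_0\delta(2w)\le1/2$. Up to a factor $O^*(2^{O(w^6\log^4w)})$, the total time is
$$\sum_{r\ge0}\binom{2g+r}r2^{(1-\gamma)(\nu-wr)}\le2^{(1-\gamma)\nu}\big(1-2^{-w/2}\big)^{-(2g+1)}\le2^{(1-\gamma)\nu+2(2g+1)2^{-w/2}}.$$
The last step uses $1-x\ge2^{-2x}$ for $0\le x\le1/2$.

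Since $\ell\le w/4$, for large enough $C$ we have
$$2(2g+1)2^{-w/2}\le10\nu\,2^{-w/4}\le\gamma\nu/2.$$
Since $\nu\ge\ell^{14}$, the term $O(w^6\log^4w)$ is at most $\gamma\nu/4+O(1)$. The savings are therefore at least $\gamma/4=\Omega(\delta(\ell))$. ∎

## 5. Proofs of the theorems

**Proof of Theorem 1.** Write $\mathrm{wt}$ for the literal weights. Introduce a bit $y_C$ for each clause $C$, and apply inclusion–exclusion over the set of clauses with $y_C=1$. An assignment falsifies all these clauses exactly when none of them contains one of its true literals. The weighted model count is therefore
$$\sum_{y\in\{0,1\}^m}\ \prod_C(1-2y_C)\ \prod_x\Big(\mathrm{wt}(x)\prod_{C\ni x}(1-y_C)+\mathrm{wt}(\bar x)\prod_{C\ni\bar x}(1-y_C)\Big).$$

This has the form (5), with $\nu=m$ and $g=m+n$. Every factor is a function of at most two conjunctions. If $n\le2^\ell m$, then $g\le2^{\ell+1}m$, and Proposition 8 proves the first claim of part 1.

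For a $k$-CNF, first factor out the variables that occur in no clause. At most $km$ variables remain, so we may take $\ell=\log k$.

If every variable occurs in at most $d$ clauses, then every factor depends on at most $d$ of the bits $y_C$. Proposition 7 proves part 2. ∎

**Proof of Theorem 2.** For part 1, give each clause the factor that equals $2^{n+1}$ when the clause is satisfied and $1$ otherwise. This is a function of one conjunction. The digits of $Z$ in base $2^{n+1}$ are the required counts. Apply Proposition 7 or Proposition 8.

For part 2, take $\rho=128K^2\kappa$ and $s=\lceil(\log N)/\rho\rceil$. Add isolated vertices so that there are exactly $2^{\rho s}=O_K(N)$ vertices. Each row of an array then names a vertex. Let $F_j$ indicate that the rows other than $j$ form a hyperedge. The sum in Proposition 4 is $K!$ times the number of hypercliques.

Proposition 4 and Chinese remaindering compute this sum in time $O_K(N^{K-2/\rho}\,\mathrm{polylog}\,N)$. Since $\rho=O(K^6\log^3K)$, the claim follows. ∎
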